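# Deterministic Dynamic Edge Colouring in Polylogarithmic Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an $n$-vertex graph undergoing edge insertions and deletions, and let $\Delta$ be its current maximum degree. We give a deterministic algorithm that maintains a proper edge-colouring of $G$ with at most $\max\{\Delta+1,(1+\varepsilon)\Delta\}$ colours in $\varepsilon^{-O(1)}\log^7 n$ worst-case time per update. The best previous deterministic bound [Christiansen SODA'26] was $2^{\tilde O(\sqrt{\log n})}$ for fixed $\varepsilon$, and was amortised.

The algorithm has two new components, both deterministic and with worst-case guarantees: a $(\Delta+1)$-edge-colouring algorithm with update time polynomial in $\log n$ and a degree bound, and a splitter of constant depth that reduces the degree to $\varepsilon^{-O(1)}$. It also works for bipartite multigraphs, where we show that a polynomial dependence on $\varepsilon^{-1}$ is necessary.

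## 1 Introduction & Related Work

A proper $k$-edge-colouring gives each edge a colour from $[k]=\{1,\dots,k\}$ so that edges with a common endpoint receive different colours. A graph of maximum degree $\Delta$ needs at least $\Delta$ colours, and Vizing [Viz64] proved that $\Delta+1$ suffice for simple graphs. In the dynamic problem, edges are inserted and deleted one at a time, and the colouring must be repaired quickly after each update.

With $2\Delta-1$ colours, a new edge always has a free colour. Bhattacharya, Chakrabarty, Henzinger and Nanongkai [BCHN18] find one deterministically in $O(\log\Delta)$ time. Below this threshold, the fast algorithms for general graphs are randomised. Duan, He and Zhang [DHZ19] maintain $(1+\varepsilon)\Delta$ colours in $\mathrm{poly}(\log n,\varepsilon^{-1})$ amortised time when $\Delta$ is large. Christiansen [Chr23] removed the condition on $\Delta$ and made the bound worst-case. Against an oblivious adversary, Bhattacharya, Costa, Panski and Solomon [BCPS24a] achieved $\mathrm{poly}(\varepsilon^{-1})$ expected time for large $\Delta$, and Ghaffari and Peng [GhP26] recently extended this to all $\Delta\ge\tilde\Theta(\varepsilon^{-2})$.

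To our knowledge, the only deterministic algorithm below the threshold with subpolynomial update time on all graphs is that of Christiansen [Chr26]. It uses $(1+\varepsilon)\Delta$ colours and has amortised update time $2^{\tilde O(\sqrt{\log n})}$, where $\tilde O$ hides factors of $\log\log n$ and $\log\varepsilon^{-1}$. We show that polylogarithmic time needs neither randomness nor amortisation.

**Theorem 1.1 (Informal).** *A proper $\lceil(1+\varepsilon)\Delta\rceil$-edge-colouring of a dynamic graph can be maintained deterministically in $\mathrm{poly}(\log n,\varepsilon^{-1})$ worst-case time per update.*

### 1.1 Main technical challenges

Like [GKMU18, Chr26, GhP26], we partition the edges into subgraphs of low degree and colour each subgraph from its own palette. In [Chr26], each of these two tasks costs $2^{\tilde O(\sqrt{\log n})}$, for unrelated reasons.

The first obstacle is the depth of the partition. A deterministic splitter has to move edges between parts. In a hierarchy of splitters, the moves on one level are updates to the next, so the costs multiply. A single splitter of [Chr26] takes time polynomial in its number of parts, and balancing the two effects leads to about $\sqrt{\log n}$ levels.

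The second obstacle is finding a short sequence of recolourings in a low-degree graph. Such sequences exist in the form of multi-step Vizing chains, and random choices find them quickly [Ber22, BD23, Chr23]. The algorithm of [Chr26] instead stores chains for every starting point. One recoloured edge can invalidate $\Delta^{\Theta(i)}$ stored chains with $i$ steps, so that algorithm is limited to about $\sqrt{\log n}$ steps, each very long.

### 1.2 Further Related Work

For graphs of arboricity $\alpha$, a $(\Delta+O(\alpha))$-edge-colouring can be maintained deterministically in polylogarithmic amortised time [BCPS24b, CRV24]. Haeupler et al. [HMR+26] give a randomised $(1+\varepsilon)\Delta$ algorithm against an adaptive adversary, with amortised time $(\Delta\log n)^{O(\log\varepsilon^{-1})}$ for large enough $\Delta$. The number of recolourings per update, without a comparable time bound, is studied in [CHL+18, SK26]. Statically, $\Delta+1$ colours can be found in randomised near-linear time [ABB+25] and deterministic almost-linear time [ABB+26]. Expanders have been used to derandomise streaming edge-colouring [CCZ25].

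### 1.3 Results

All our algorithms are deterministic and all their bounds are worst-case. The main result is the following.

**Theorem 1.2.** *Let $G$ be a dynamic graph and $0<\varepsilon\le1$. In $\varepsilon^{-O(1)}\log^7n$ time per update, we can maintain a proper edge-colouring in which no colour exceeds $\max\{\Delta+1,(1+\varepsilon)\Delta\}$, where $\Delta$ is the current maximum degree. Moreover, the colour of each edge $uv$ is at most $\max\{(1+\varepsilon)d(u),(1+\varepsilon)d(v),O(\varepsilon^{-5})\}$.*

The colouring is explicit: each edge stores its colour. By contrast, [DHZ19, Chr26] handle a changing $\Delta$ by keeping many colourings and switching between them. A known degree bound saves two logarithmic factors.

**Theorem 1.3.** *If the maximum degree never exceeds a given $\Delta_{\max}$, then we can maintain a proper edge-colouring with at most $\max\{\Delta_{\max}+1,(1+\varepsilon)\Delta_{\max}\}$ colours in $\varepsilon^{-O(1)}\log^5n$ time per update.*

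The next two theorems address the two obstacles. The *recourse* of an update is the number of edges whose colour, label or part it changes.

**Theorem 1.4.** *For $0<\varepsilon\le 1$ there is an $L_0=\varepsilon^{-O(1)}$ with the following property. Given a degree bound $\Delta_{\max}$ with $L_0\le\Delta_{\max}\le n$, we can maintain a partition of the edges into $k$ graphs of maximum degree at most $D=\varepsilon^{-O(1)}$, where $k(D+1)\le(1+\varepsilon)\Delta_{\max}$. The update time is $\varepsilon^{-O(1)}\log^3n$ and the recourse is $\varepsilon^{-O(1)}\log^2n$.*

**Theorem 1.5.** *Given a degree bound $\Delta_{\max}$, we can maintain a proper edge-colouring with colours from $[\Delta+1]$, where $\Delta\le\Delta_{\max}$ is the current maximum degree. The update time is $O(\Delta_{\max}^{21}\log^3n)$ and the recourse is $O(\Delta_{\max}^{8}\log^2n)$.*

The previous deterministic bound, for $\Delta_{\max}+1$ colours, was $(\Delta_{\max}+1)^{\tilde O(\sqrt{\log n})}$ [Chr26].

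Ideally one would have $\Delta+1$ colours in polylogarithmic time for every $\Delta$. We do not achieve this. For simple graphs it remains open even with randomisation, as does the weaker goal of $\Delta+O(\Delta^{1-\mu})$ colours for a constant $\mu>0$ [BCPS24b]. For bipartite multigraphs we rule out both.

**Theorem 1.6.** *Theorems 1.2–1.5 also hold if $G$ is at all times a bipartite multigraph of maximum degree less than $n$. For this class, if $\Delta$ is even and $1\le b\le\Delta/8$, then every algorithm that maintains a proper $(\Delta+b)$-edge-colouring under the degree bound $\Delta$ has amortised recourse $\Omega(\Delta/b)$.*

The exponent of $\varepsilon^{-1}$ in our upper bounds is a large constant, which we have not optimised.

## 2 Informal Overview

### 2.1 The overall approach

Theorem 1.3 follows by running Theorem 1.5 on each part given by Theorem 1.4. The splitter itself is also built from Theorem 1.5, applied to auxiliary graphs of degree $\varepsilon^{-O(1)}$. Recourse is therefore multiplied only a constant number of times.

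### 2.2 Dynamic splitters

We want $k$ parts of degree about $L=\Delta_{\max}/k$. A greedy rule, which never moves an edge, gives $k$ groups of degree about $2L$. We identify the groups with the vertices of an expander of degree $t=\varepsilon^{-O(1)}$. Each group is divided evenly into $t$ pieces, and one piece is sent to each of its neighbours in the expander.

After this single averaging step, every vertex of $G$ has only a tiny fraction of its edges in excess of the capacities of the parts. Each vertex rejects its excess edges, and these are placed in the gaps left by the other edges. A vertex may lose many edges to rejections by its neighbours, but it then has correspondingly many gaps. A small reserve at the rejecting endpoint ensures that a suitable part always exists.

### 2.3 $(\Delta+1)$-edge-colouring of low-degree graphs

A Vizing chain colours an edge by shifting a fan and swapping the colours on a two-coloured path. If the path is long, we can cut it at any of its first $\ell$ vertices and start again from there. As in [Ber22, Chr23, Chr26], we use that each vertex can be reached in one such step from only $\mathrm{poly}(\Delta_{\max})$ vertices, however large $\ell$ is.

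We store no chains. Each vertex instead has a *level*, roughly one more than the median level along the worst long path starting near it. For $\ell=\mathrm{poly}(\Delta_{\max})\log n$, the number of vertices decays geometrically with the level. Always cutting at a lower level therefore ends the chain in $O(\log n)$ steps.

A median remains useful until a constant fraction of its $\ell$ inputs has changed, so levels can be recomputed lazily. The chain must also avoid the edges it has already recoloured, and we show that looking one step ahead is enough for this.

### 2.4 Outline of the paper

Section 3 collects notation and tools. Section 4 proves Theorem 1.4, using Theorem 1.5 as a black box. Section 5 proves Theorem 1.5 and is independent of Section 4. Section 6 proves the remaining theorems.

## 3 Preliminaries & Notation

Graphs are simple except in Section 6.3. They have $n\ge2$ vertices and start without edges. We write $d(v)$ for the degree of $v$, $N[v]$ for its closed neighbourhood, and $x^+=\max\{x,0\}$. We may assume $\varepsilon\ge1/n$ and $\Delta_{\max}\le n$, since more extreme values can be replaced by these.

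We use a word RAM with polynomial space. Arrays are initialised lazily with constant overhead, so the only preprocessing is the computation of parameters.

A *packed list* keeps its $s$ elements in positions $1,\dots,s$. An insertion appends, and a deletion moves the last element into the vacated position. Each operation thus moves at most one other element.

### 3.1 Three tools

The first tool is the binary search of [BCHN18].

**Lemma 3.1.** *Arrays of length $k$ can be stored so that the following take $O(1+\log k)$ time: changing an entry, and, given two arrays $f$ and $g$, finding an index $x$ with $f(x)+g(x)\le\frac1k\sum_y(f(y)+g(y))$.*

*Proof.* Store each array at the leaves of a balanced binary tree of fixed shape, with subtree sums. Descend from the root, always into a child over whose leaves the average of $f+g$ is smallest. ∎

The second is the zeroing game of Dietz and Sleator [DS87]. We include the proof.

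**Lemma 3.2.** *Consider $n$ counters, initially zero. In each round an adversary increases counters by at most $W$ in total and may reset any of them to zero. The round ends with a largest counter being reset to zero. Then no counter ever exceeds $W(2+\ln n)$.*

*Proof.* Let $s_j$ be the sum of the $j$ largest counters at the end of a round. We show by induction on the rounds that $s_j\le jW(1+\sum_{i=j+1}^n1/i)$. For $j<n$, the next value of $s_j$ is at most $\frac j{j+1}(s_{j+1}+W)$, which satisfies the bound. The next value of $s_n$ is at most $\frac{n-1}n(nW+W)\le nW$. Hence $s_1\le W(1+\ln n)$, and within a round a counter gains at most $W$. ∎

The third is the Margulis–Gabber–Galil expander ([GG81]; see [HLW06, Theorem 8.2]).

**Theorem 3.3.** *For $a\ge1$, consider the eight permutations of $\mathbb Z_a^2$ that send $(x,y)$ to $(x\pm2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm2x)$ and $(x,y\pm(2x+1))$. The average $M_0$ of their permutation matrices satisfies $\|M_0f\|_2\le\frac{5\sqrt2}8\|f\|_2\le0.9\|f\|_2$ for every $f$ whose entries sum to zero.*

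### 3.2 Paths and fans

Let $G$ have maximum degree less than $q$. A partial colouring is a map $c:E\to[q]\cup\{\neg\}$, where $\neg$ means uncoloured. All partial colourings below are proper. We write $A_c(v)$ for the set of colours *available* at $v$, that is, not used on an edge at $v$. This set is never empty.

Fix a length parameter $\ell$. Let $\beta\in A_c(w)$ and $\alpha\ne\beta$. In the subgraph formed by the colours $\alpha$ and $\beta$, the component of $w$ is a path $p_0p_1\dots$ with $p_0=w$, possibly without edges. The *probe* $P_c(w,\alpha,\beta)$ consists of the first $\ell+2$ edges of this path, or of the whole path if it has fewer. A probe is *long* if it has $\ell+2$ edges and *short* otherwise. The *core* of a long probe is $\{p_1,\dots,p_\ell\}$.

The next lemma is Vizing's fan argument, combined with the second fan lemma of [GrP20, Ber22].

**Lemma 3.4.** *Let $uv$ be uncoloured under $c$, and let $\varphi(x)\in A_c(x)$ be given for each $x\in N[u]$. Let $K$ be either empty, or a pair of colours with $\varphi(u)\notin K$ and $K\cap A_c(u)\neq\emptyset$.*

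*In $O(q+\ell)$ time we can find a neighbour $w$ of $u$, a colour $\alpha$, and a partial colouring $c'$ obtained by permuting the values of $c$ on the edges at $u$. They satisfy $c'(uw)=\neg$, $\alpha\in A_{c'}(u)$ and $\beta:=\varphi(w)\in A_{c'}(w)$, and one of the following holds.*

- *(i) $\alpha=\beta$.*
- *(ii) $\{\alpha,\beta\}=K$ and $P_{c'}(w,\alpha,\beta)=P_c(w,\alpha,\beta)$.*
- *(iii) $\alpha=\varphi(u)\ne\beta$ and $\{\alpha,\beta\}\cap K=\emptyset$. Also $P_{c'}(w,\alpha,\beta)=P_c(w,\alpha,\beta)$, and this probe is long or avoids $u$.*

*Proof.* Let $w_0=v$. Given $w_0,\dots,w_j$, stop if $\varphi(w_j)\in A_c(u)\cup K$ or if $\varphi(w_j)=\varphi(w_i)$ for some $i<j$. Otherwise let $uw_{j+1}$ be the edge of colour $\varphi(w_j)$. These edges are distinct, so the $w_i$ are distinct and the process stops, say at $w_j$.

For $r\le j$, let $c^r$ give $uw_s$ the colour $\varphi(w_s)$ for all $s<r$ and leave $uw_r$ uncoloured. This is a proper partial colouring that permutes the values at $u$, and $\varphi(w_r)$ remains available at $w_r$.

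If $\varphi(w_j)\in A_c(u)$, then $c^j$ and $w_j$ give (i). Otherwise, if $\varphi(w_j)\in K$, let $\alpha$ be the other colour of $K$, which is available at $u$. No edge of the fan has a colour in $K$, so $c^j$ and $w_j$ give (ii).

In the remaining case, $\beta=\varphi(w_j)=\varphi(w_i)$ with $i<j$, and $\beta\notin A_c(u)\cup K$. Put $\alpha=\varphi(u)$. The colourings $c$ and $c^i$ have the same $\alpha\beta$-subgraph. So if $P_c(w_i,\alpha,\beta)$ is long or avoids $u$, then $c^i$ and $w_i$ give (iii).

If not, this probe is a whole component. Its ends are $w_i$ and $u$, and its last edge is $w_{i+1}u$. The vertex $w_j$ misses $\beta$ and is neither end, so it lies in a different component. Passing to $c^j$ changes the $\alpha\beta$-subgraph only by replacing $uw_{i+1}$ with $uw_i$. The component of $w_j$ is therefore unchanged and avoids $u$, so $c^j$ and $w_j$ give (iii). ∎

## 4 Dynamic splitters

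In this section we prove Theorem 1.4, assuming Theorem 1.5.

### 4.1 Splitting into few parts

We begin with the standard device of cutting a vertex into copies of small degree.

**Lemma 4.1.** *For $t\ge2$, we can maintain labels from $[t]$ on the edges of a dynamic graph so that each vertex $v$ has at most $d(v)/(t-1)+1$ edges of each label. The update time is $t^{O(1)}\log^3n$ and the recourse is $t^{O(1)}\log^2n$.*

*Proof.* Keep the edges at $v$ in a packed list, and attach the edge in position $p$ to the copy $(v,\lceil p/(t-1)\rceil)$ of $v$. This gives a simple graph on $n^2$ vertices with maximum degree at most $t-1$. An update of $G$ moves at most two other edges, so it causes $O(1)$ updates of this graph, with deletions performed first.

Colour this graph from $[t]$ by Theorem 1.5 and use the colours as labels. Only $\lceil d(v)/(t-1)\rceil$ copies of $v$ have edges, and each has at most one edge of each colour. ∎

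### 4.2 Primary parts

Put $\delta=1/\lceil3/\varepsilon\rceil$. Let $r$ be the least integer with $\lambda:=0.9^r\le\delta^2/8$, and put $t=8^r$. Then $8/\delta^2\le t\le\varepsilon^{-O(1)}$. Define
$$L_0=2t/\delta,\qquad k=\big\lfloor\sqrt{\Delta_{\max}/L_0}\big\rfloor^2,\qquad L=\Delta_{\max}/k,\qquad C=\lceil(1+\delta)L\rceil,\qquad C'=\lceil\delta L\rceil .$$
Since $\Delta_{\max}\ge L_0$, we have $L_0\le L\le4L_0$.

Identify $[k]$ with $\mathbb Z_{\sqrt k}^2$. Let $\pi_1,\dots,\pi_t$ be the $t$ compositions of $r$ permutations from Theorem 3.3, listed with repetition. The operator $M=M_0^r$ is given by $(Mf)(y)=\frac1t\sum_sf(\pi_s^{-1}(y))$.

Each edge receives a *group* $x\in[k]$ when it is inserted, and keeps it. Let $f_v(x)$ be the number of edges at $v$ in group $x$. A new edge $uv$ joins a group with $f_u(x)+f_v(x)\le2L$, found by Lemma 3.1. Hence $f_v(x)\le2L+1\le3L$ at all times.

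We run Lemma 4.1 on each group. An edge in group $x$ with label $s$ has *primary part* $\pi_s(x)$. Let $p_y(v)$ be the number of edges at $v$ with primary part $y$.

**Lemma 4.2.** *Every vertex $v$ satisfies $\sum_y(p_y(v)-C)^+\le\delta^2kL/2$.*

*Proof.* Write $f=f_v$, and let $\bar f=d(v)/k\le L$ be its mean. By Lemma 4.1,
$$p_y(v)\le\sum_{s=1}^t\Big(\frac{f(\pi_s^{-1}(y))}{t-1}+1\Big)=\frac t{t-1}(Mf)(y)+t .$$
Since $t-1\ge2/\delta$ and $t\le\delta L/2$, we have $\frac t{t-1}\bar f+t\le(1+\delta)L\le C$. So $(p_y(v)-C)^+\le2\,|(Mf)(y)-\bar f|$.

Also $\|f-\bar f\|_2^2\le\|f\|_2^2\le3L\cdot kL$. The Cauchy–Schwarz inequality and Theorem 3.3 now give
$$\sum_y(p_y(v)-C)^+\le2\sqrt k\,\lambda\,\|f-\bar f\|_2\le4\lambda kL\le\delta^2kL/2. \qquad ∎$$

### 4.3 Placing the excess edges

For each $v$ and $y$, keep the edges at $v$ with primary part $y$ in a packed list. The vertex $v$ *rejects* the edges in positions above $C$. An edge rejected by neither endpoint is *regular*. Any other edge is *displaced*. Its *tail* is a rejecting endpoint, the smaller one if both reject, and its other endpoint is its *head*. By Lemma 4.2, each vertex is the tail of at most $\delta^2kL/2$ edges.

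Regular edges are placed in their primary parts, and displaced edges may be placed in any part. Among the edges at $v$ placed in part $y$, let $b_y(v)$ count the displaced edges with tail $v$, and let $a_y(v)$ count all the others.

**Invariant 4.3.** *For all $v$ and $y$, we have $a_y(v)\le C$ and $b_y(v)\le C'$.*

Treating the head and the tail differently follows the low-arboricity algorithms of [BCPS24b, CRV24]. An update is processed in four steps.

1. Update the group of the edge and the labels in that group, and then the packed lists.
2. Remove from its current part every edge that was deleted, or whose primary part or list position changed. All edges that remain placed keep their status.
3. Place each unplaced regular edge in its primary part $y$. If an endpoint $v$ has $a_y(v)=C$, first remove from part $y$ a displaced edge with head $v$.
4. Place each unplaced displaced edge, with tail $u$ and head $v$, in a part $y$ with $a_y(v)<C$ and $b_y(u)<C'$.

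**Lemma 4.4.** *Steps 3 and 4 can always be carried out, in $O(\log n)$ time per edge, and they preserve Invariant 4.3.*

*Proof.* In step 3, at most $C$ regular edges at $v$ have primary part $y$, and one of them is not yet placed. So if $a_y(v)=C$, then part $y$ contains a displaced edge with head $v$. We keep a list of these edges for each $v$ and $y$.

In step 4, fewer than $\Delta_{\max}=kL$ edges at $v$ are placed. The number of parts with $a_y(v)=C$ is therefore less than $k/(1+\delta)\le(1-\delta/2)k$. The number of parts with $b_y(u)=C'$ is at most $\delta^2kL/(2C')\le\delta k/2$.

Each vertex stores the indicator arrays of these two conditions as in Lemma 3.1. The two relevant arrays have total sum less than $k$, so the search returns a part where both are zero. ∎

*Proof of Theorem 1.4.* By Invariant 4.3, every part has maximum degree at most $D=C+C'=\varepsilon^{-O(1)}$. Since $\delta L\ge3$,
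$$k(D+1)\le k\big((1+2\delta)L+3\big)\le(1+3\delta)kL\le(1+\varepsilon)\Delta_{\max}.$$
Step 1 takes $\varepsilon^{-O(1)}\log^3n$ time and changes $\varepsilon^{-O(1)}\log^2n$ primary parts. Each such change causes $O(1)$ removals in step 2. Each placement in step 3 causes at most two further removals, and step 4 causes none. The bounds follow. ∎

## 5 Deterministic Dynamic Edge-Colouring of Low-Degree Graphs

In this section we prove Theorem 1.5. Throughout, $\Delta_{\max}\ge1$ and
$$q=\Delta_{\max}+1,\qquad Q=q^3,\qquad H=\lfloor\log_2n\rfloor+1,\qquad\ell=512\,Q^2H .$$
We store a partial colouring $c$, with a table at each vertex that maps colours to edges.

### 5.1 Structural results

A *probe at $v$* is a probe under $c$ that starts in $N[v]$. We say that $v$ *sees* $z$ if $z$ lies on a probe at $v$. Every vertex starts some probe, so $v$ sees all of $N[v]$. For a vertex set $U$, let $S(U)$ be the set of vertices that see a vertex of $U$. This is a one-step version of the bichromatic skeleton of [Chr26].

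**Lemma 5.1.**

- *(a) There are at most $Q$ probes at each vertex, and each vertex is seen by at most $Q$ vertices. Both collections can be listed in $O(Q\ell)$ time.*
- *(b) Suppose some edges are inserted, deleted or recoloured, and let $U$ be the set of their endpoints. If $v\notin S(U)$ before the change, then $N[v]$, the degrees of its vertices, and the probes at $v$ are unchanged.*

*Proof.* (a) A probe at $v$ is determined by a vertex of $N[v]$ and two colours. Conversely, a vertex $z$ lies in one component for each of the $\binom q2$ colour pairs. Each such component has at most two ends, and each end lies in $N[v]$ for at most $q$ vertices $v$. Both lists are found by walking at most $\ell+2$ steps along the relevant components.

(b) All of these objects are determined by the edges and colours at vertices that $v$ sees. ∎

### 5.2 Contents of the data structures

For $k\in[q]$, let $n_k$ be the number of vertices of degree at least $k$, and let $m_k$ be the number of edges with $c(e)\notin[k]$. We maintain these numbers. A vertex $v$ is *$k$-blocked* if some vertex of $N[v]$ has degree at least $k$. At most $qn_k$ vertices are $k$-blocked.

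Each vertex $v$ has a *level* $h_k(v)\in\{0,\dots,H\}$ for every $k\in[q]$, and one counter $\sigma(v)$. All of these are initially zero. The *$k$-median* of a long probe is the $(\ell/2)$-th smallest value of $h_k$ on its core. To **refresh** $v$, we do the following.

1. For each $k$, set $h_k(v)=H$ if $v$ is $k$-blocked. Otherwise, set $h_k(v)=0$ if there is no long probe at $v$. Otherwise, set $h_k(v)=\min\{H,1+\mu\}$, where $\mu$ is the largest $k$-median of a long probe at $v$.
2. Set $\sigma(v)=0$.
3. Increase $\sigma(v')$ by one for every $v'$ that sees $v$.

The initial levels are those that a refresh would compute in the empty graph.

For each $k$ we also keep a list $\mathcal L_k$ of the vertices $v$ that have $h_k(v)<H$ and an incident edge with $c(e)\notin[k]$. The membership of $v$ is recomputed whenever $v$ is refreshed. A refresh takes $O(qQ\ell)$ time.

### 5.3 Maintaining the data structures

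To **commit** a set of changes to $G$ or $c$, with endpoint set $U$, we first compute $S(U)$ and then apply the changes. Then, for each $v\in S(U)$ in turn, we refresh $v$ and afterwards refresh a vertex whose counter is largest. Since $U\subseteq S(U)$, the lists $\mathcal L_k$ are correct after a commit.

**Lemma 5.2.** *Counters never exceed $\ell/4$, and a commit takes $O(q^7\ell|U|)$ time. After each commit, the following hold for every $k$.*

- *(a) If $h_k(v)<H$, then $v$ is not $k$-blocked, and every long probe at $v$ has at least $\ell/4$ core vertices $z$ with $h_k(z)<h_k(v)$.*
- *(b) At most $2qn_k$ vertices have $h_k(v)=H$.*

*Proof.* A refresh adds at most $Q$ to the counters in total, and every second refresh resets a largest counter. Lemma 3.2 with $W=2Q$ bounds the counters by $2Q(2+\ln n)\le6QH\le\ell/4$. By keeping the vertices in buckets according to their counters, we find a largest counter in $O(\ell)$ time. A commit performs at most $2Q|U|$ refreshes, which gives the time bound.

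Now consider a vertex $v$ after a commit. By Lemma 5.1(b), its probes and its blocked status are as they were at its last refresh. Since then, at most $\sigma(v)\le\ell/4$ of the vertices it sees have changed their levels. At least $\ell/2$ core vertices of a long probe have level at most its median, and at least $\ell/2$ have level at least its median. This proves (a).

It also shows that if $v$ is not $k$-blocked and $h_k(v)\ge i\ge1$, then $v$ sees at least $\ell/4$ vertices of level at least $i-1$. Let $\nu_i$ be the number of vertices with $h_k\ge i$. Each vertex is seen by at most $Q$ vertices, so
$$\nu_i\le qn_k+\frac{4Q}\ell\,\nu_{i-1}\le qn_k+\frac{\nu_{i-1}}2 .$$
Thus $\nu_H\le2qn_k+n2^{-H}<2qn_k+1$, which proves (b). ∎

### 5.4 Following the levels

**Lemma 5.3.** *Let $e=uv$ satisfy $c(e)\notin[k]$ and $h_k(u)<H$. In $O(QH\ell^2)$ time we can compute a proper partial colouring that differs from $c$ on $O(H\ell)$ edges. Its multiset of values is that of $c$, with one copy of $c(e)$ replaced by a colour from $[k]$.*

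The procedure works on a second copy of the colour tables. While it runs, $c$ and the levels are frozen. The terms "probe at" and "sees", and the sets $S(\cdot)$, always refer to $c$. Put $\varphi(x)=\min A_c(x)$.

Let $c_1$ be $c$ with $e$ uncoloured. Put $u_1=u$, $v_1=v$ and $K_0=Z_0=\emptyset$. Round $i=1,2,\dots$ proceeds as follows.

1. Apply Lemma 3.4 to $c_i$, $u_iv_i$, $\varphi$ and $K_{i-1}$. Obtain $c_i'$, $w$, $\alpha$ and $\beta=\varphi(w)$. If $\alpha=\beta$, give $u_iw$ this colour and stop.
2. Put $K_i=\{\alpha,\beta\}$ and $P_i=P_{c_i'}(w,\alpha,\beta)=p_0p_1\dots$. If $P_i$ is short, swap $\alpha$ and $\beta$ on it, colour $u_iw$ with $\alpha$, and stop.
3. Put $Y_i=Z_{i-1}\cup N[u_i]$ and $Z_i=Y_i\cup V(P_i)$. Choose a core vertex $u_{i+1}=p_j$ of $P_i$ such that:
   - **(C1)** $h_k(u_{i+1})<h_k(u_i)$;
   - **(C2)** $u_{i+1}\notin S(Y_i)$;
   - **(C3)** no probe at $u_{i+1}$ with colour pair $K_i$ shares a vertex with $P_i$;
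   - **(C4)** every long probe at $u_{i+1}$ has at most $\ell/16$ core vertices in $S(Z_i)$.

   Put $v_{i+1}=p_{j+1}$. Uncolour $p_jp_{j+1}$, swap $\alpha$ and $\beta$ on $p_0\dots p_j$, and colour $u_iw$ with $\alpha$. Call the result $c_{i+1}$.

Conditions (C2) and (C3) ensure that the next round follows a probe of the frozen colouring. Condition (C4) ensures that (C2) can be met again. By (C1), there are at most $H$ rounds.

**Claim 5.4.** *The following hold in every round $i$ that is reached.*

- *(a) The hypotheses of Lemma 3.4 hold, and $\alpha,\beta\in[k]$.*
- *(b) If step 2 is reached, then $P_i=P_c(w,\alpha,\beta)$, and $P_i$ is long or avoids $u_i$.*
- *(c) If step 3 is reached, then some core vertex satisfies (C1)–(C4).*
- *(d) If step 3 is reached, then $c_{i+1}$ is proper. It differs from $c$ only on edges with both ends in $Y_i$ and on edges of $P_i$ other than the last. Every edge of $P_i$ has a colour in $K_i$ under $c$, and a value in $K_i\cup\{\neg\}$ under $c_{i+1}$.*

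*Proof.* We use induction on $i$.

(a) For $i=1$, uncolouring $e$ only makes more colours available, so the hypotheses hold. Let $i>1$ and $x\in N[u_i]$. By (C2), $x\notin Y_{i-1}$. So by (d), if an edge at $x$ has changed, then it lies on $P_{i-1}$ and $x$ is an interior vertex of $P_{i-1}$. In that case both colours of $K_{i-1}$ were already present at $x$ under $c$. Hence $A_c(x)\subseteq A_{c_i}(x)$, and $\varphi(x)$ is still available.

The vertex $u_i$ is interior to $P_{i-1}$, so $\varphi(u_i)\notin K_{i-1}$. One of its two edges on $P_{i-1}$ is now uncoloured, so a colour of $K_{i-1}$ is available at $u_i$.

For every $i$ we have $h_k(u_i)<H$, so $u_i$ is not $k$-blocked. Thus $\varphi(x)\le d(x)+1\le k$ for all $x\in N[u_i]$. Since $\beta=\varphi(w)$ and $\alpha\in\{\beta,\varphi(u_i)\}\cup K_{i-1}$, both colours lie in $[k]$.

(b) Let $P=P_c(w,\alpha,\beta)$, which is a probe at $u_i$. We show that $c$ and $c_i$ have the same $\alpha$-edge and the same $\beta$-edge at every vertex of $P$. Then $P=P_{c_i}(w,\alpha,\beta)$, which equals $P_i$ by Lemma 3.4.

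For $i=1$, the two colourings differ only on $e$, whose value lies outside $[k]$ in both. For $i>1$, condition (C2) shows that $P$ avoids $Y_{i-1}$, so by (d) only edges of $P_{i-1}$ could matter. In outcome (iii) of Lemma 3.4, these edges have neither colour $\alpha$ nor $\beta$ in either colouring. In outcome (ii), $P$ is disjoint from $P_{i-1}$ by (C3).

Finally, in outcome (iii) the probe is long or avoids $u_i$ by Lemma 3.4. In outcome (ii), which requires $i>1$, it avoids $u_i$ because $u_i$ lies on $P_{i-1}$.

(c) By (b), $P_i$ is a long probe at $u_i$. By Lemma 5.2(a), at least $\ell/4$ of its core vertices satisfy (C1). We count the core vertices that violate the other conditions.

- We have $S(Y_i)=S(Z_{i-1})\cup S(N[u_i])$. The first set contains at most $\ell/16$ core vertices, by (C4) in the previous round or because $Z_0=\emptyset$. The second has at most $qQ$ vertices.
- A probe with colour pair $K_i$ that meets $P_i$ starts at one of the two ends of the component of $P_i$ under $c$. So at most $2q$ vertices violate (C3).
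- We have $|Z_i|\le H(q+\ell+3)\le2H\ell$, so $|S(Z_i)|\le2QH\ell$. A vertex that violates (C4) sees more than $\ell/16$ vertices of $S(Z_i)$, each of which is seen by at most $Q$ vertices. So at most $32Q^2H=\ell/16$ vertices violate (C4).

Since $qQ+2q\le\ell/16$, at most $3\ell/16<\ell/4$ core vertices are excluded in total.

(d) Under $c_i'$, the vertex $u_i$ misses $\alpha$. So it is not interior to $P_i$, and it is not $p_0$. After $p_jp_{j+1}$ is uncoloured, $p_0\dots p_j$ is therefore a whole $\alpha\beta$-component that avoids $u_i$. The swap keeps the colouring proper and makes $\alpha$ available at $w$, so $u_iw$ can take $\alpha$.

Edges changed in earlier rounds have both ends in $Z_{i-1}$. The edges at $u_i$, which include $e$ when $i=1$, have both ends in $N[u_i]$. The remaining changes are on $p_0\dots p_{j+1}$, where $j\le\ell$. The statement about the colours on $P_i$ follows from (b) and the construction. ∎

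*Proof of Lemma 5.3.* By Claim 5.4 every round is well defined. If the procedure stops in step 2, then $P_i$ is a whole component avoiding $u_i$, so the final colouring is proper.

Lemma 3.4 preserves the multiset of values. So does step 3, in which each edge of the path $u_ip_0\dots p_j$ takes the colour of the edge after it and $p_jp_{j+1}$ becomes uncoloured. The last round replaces one $\neg$ by $\alpha$ or $\beta$, both of which lie in $[k]$.

Each round changes $O(\ell)$ edges and adds $O(\ell)$ vertices to $Z_i$. We maintain marks on the vertices of $S(Y_i)$, $S(Z_i)$ and $P_i$, at a cost of $O(Q\ell^2)$ per round. Each of the $\ell$ candidates is then tested in $O(Q\ell)$ time by tracing its probes. The marks are erased at the end. ∎

### 5.5 The proof of Theorem 1.5

Between updates we maintain the following.

**Invariant 5.5.** *For every $k\in[q]$, we have $m_k\le2q^2n_k$.*

For $k=\Delta+1$ we have $n_k=0$. The invariant then says that every edge has a colour from $[\Delta+1]$, as required.

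**Description of the algorithm.** A new edge is added uncoloured, and a deleted edge is removed. We commit this change. Then, while some $k$ violates the invariant, we take a vertex $u\in\mathcal L_k$ and an edge $e$ at $u$ with $c(e)\notin[k]$. We apply Lemma 5.3 to $e$ and commit the result.

**Correctness.** By Lemma 5.2(b), at most $2q^2n_k$ edges touch a vertex with $h_k=H$. So $\mathcal L_k$ is non-empty whenever $k$ violates the invariant.

Let $\Psi=\sum_k(m_k-2q^2n_k)^+$, which is zero before the update. An insertion raises each $m_k$ by one and lowers no $n_k$, so it raises $\Psi$ by at most $q$. A deletion lowers $\sum_kn_k$ by two and raises no $m_k$, so it raises $\Psi$ by at most $4q^2$.

An application of Lemma 5.3 replaces a value outside $[k]$ by a colour in $[k]$. This lowers $m_k$ by one and raises no other $m_{k'}$. The loop therefore ends after at most $4q^2$ iterations.

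**Analysis.** Each iteration recolours $O(H\ell)$ edges. Its time is dominated by the commit, which takes $O(q^7H\ell^2)=O(q^{19}\log^3n)$. The update time is thus $O(q^{21}\log^3n)$, and the recourse is $O(q^2H\ell)=O(q^8\log^2n)$. ∎

## 6 Putting it all together

### 6.1 The algorithm for a known degree bound

*Proof of Theorem 1.3.* If $\Delta_{\max}<L_0$, we use Theorem 1.5 directly. Otherwise we maintain the partition of Theorem 1.4 and run Theorem 1.5 on each part, with degree bound $D$ and a separate palette of $D+1$ colours. This uses $k(D+1)\le(1+\varepsilon)\Delta_{\max}$ colours.

Once the splitter has processed an update, we first delete the affected edges from their old parts and then insert them into their new parts. The degree bounds therefore hold throughout. There are $\varepsilon^{-O(1)}\log^2n$ such operations, each taking $\varepsilon^{-O(1)}\log^3n$ time. ∎

### 6.2 Dynamic $\Delta$

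We now prove Theorem 1.2. We cut the colours into blocks of geometrically increasing size. The edges whose larger endpoint degree is about $d$ are spread evenly over the blocks that cover the first $d$ colours.

Put $g=\lceil40/\varepsilon\rceil$, $\delta=1/g$ and $t=2g^3$. Let $D_0=4g^5$ and $D_i=\lceil(1+\delta)D_{i-1}\rceil$, stopping at the first value that is at least $n$. Define $I_0=(0,D_0]$ and $I_j=(D_{j-1},D_j]$, and let $w_j$ be the length of $I_j$. Then
$$D_j\le(1+2\delta)D_{j-1},\qquad w_j\ge\delta D_j/2,\qquad t\sum_i1/D_i\le2gt/D_0=\delta .$$

**Degree estimates.** We use a round-robin scheme, as in [SW20, Chr26]. To *inspect* an edge $e=uv$ is to store $\tilde d(e)=\max\{d(u),d(v)\}$. Each vertex keeps its edges in a queue. A new edge is inspected and joins the back of both its queues. After each update at $v$, the first $\min\{g,d(v)\}$ edges in the queue of $v$ are inspected and moved to the back.

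Suppose $v$ had degree $d'$ when $e$ was last inspected. Fewer than $d'$ edges then preceded $e$ in the queue of $v$, and each later update at $v$ moved $g$ of them behind $e$. So there have been at most $\delta d'$ such updates. Hence, after every update,
$$(1-\delta)\,\tilde d(uv)\le\max\{d(u),d(v)\}\le(1+\delta)\,\tilde d(uv).\tag{1}$$

**Blocks.** An edge has *class* $i$ if $\tilde d(e)\in I_i$. We run Lemma 4.1 with $t$ labels on each class. An edge of class $i$ with label $s$ goes to the *block* $j$ for which $I_j$ contains
$$x_{i,s}=\big(\delta+(1-\delta)s/t\big)D_i .$$
Since $\delta D_i<x_{i,s}\le D_i$, we have $j\le i$.

**Lemma 6.1.** *Block $j$ has maximum degree at most $B_j=\lfloor(1+7\delta)w_j\rfloor$.*

*Proof.* Let $t_{ij}$ be the number of labels $s$ with $x_{i,s}\in I_j$. These points are equally spaced, so $t_{ij}\le\frac{tw_j}{(1-\delta)D_i}+1$. If $t_{ij}>0$, then $D_j>\delta D_i$. This gives $w_j\ge\delta^2D_i/2$, that is, $1\le\delta tw_j/D_i$. In all cases, therefore, $t_{ij}\le(1+3\delta)tw_j/D_i$.

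Let $d_i(v)$ count the edges of class $i$ at $v$. By (1), $d_i(v)>0$ implies $d(v)\le(1+\delta)D_i$. Hence $\sum_id_i(v)/D_i\le1+\delta$. By Lemma 4.1, the degree of $v$ in block $j$ is at most
$$\sum_it_{ij}\Big(\frac{d_i(v)}{t-1}+1\Big)\le(1+3\delta)\,w_j\big((1+\delta)^2+\delta\big)\le(1+7\delta)\,w_j. \qquad ∎$$

*Proof of Theorem 1.2.* Block $j$ receives a palette of $\lfloor(1+\delta)B_j\rfloor$ colours, and the palettes are laid out consecutively from colour 1. Since $B_j\ge g$, each palette has at least $B_j+1$ colours. We colour block 0 by Theorem 1.5, and every other block by Theorem 1.3 with parameter $\delta$. As before, changes are passed to the blocks with deletions first.

An edge of class $i$ lies in a block $j\le i$. Its colour is therefore at most $(1+\delta)(1+7\delta)D_i\le(1+9\delta)D_i$. For $i=0$ this is $O(\varepsilon^{-5})$. For $i\ge1$, put $d=\max\{d(u),d(v)\}$. By (1), the colour of $uv$ is at most
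$$\frac{(1+9\delta)(1+2\delta)}{1-\delta}\,d\le(1+13\delta)\,d\le(1+\varepsilon)\,d .$$
This proves the bound for individual edges.

If $\Delta\ge(1-\delta)D_0$, then the edges of class 0 also have colour at most $(1+\varepsilon)\Delta$. If $\Delta<(1-\delta)D_0$, then by (1) every edge has class 0. In that case block 0 is all of $G$, and Theorem 1.5 uses only colours from $[\Delta+1]$.

An update changes the class of $O(g)$ edges. By Lemma 4.1, it therefore causes $\varepsilon^{-O(1)}\log^2n$ updates to the blocks. Each of these takes $\varepsilon^{-O(1)}\log^5n$ time. ∎

### 6.3 Bipartite multigraphs

*Proof of Theorem 1.6.* Apart from the bound $\Delta<n$, simplicity was needed only in Lemma 3.4. Subgraphs of a bipartite multigraph are bipartite, and so is the graph of copies in Lemma 4.1. For the upper bounds it thus suffices to prove Lemma 3.4 for bipartite multigraphs.

Take $w=v$ and $c'=c$. If $\varphi(v)\in A_c(u)$, we have (i). Otherwise, if $\varphi(v)\in K$, we have (ii). Otherwise put $\alpha=\varphi(u)$. The path from $v$ could enter $u$ only along a $\beta$-edge, hence after an even number of edges. This would close an odd cycle with $uv$, so (iii) holds.

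The lower bound uses the rigidity of alternating colour sets, as does [CHL+18]. Let $r=\Delta/2$ and $s=\lfloor r/(4b)\rfloor\ge1$. A *link* is a bundle of $r$ parallel edges. Build two disjoint paths of links, $x_0\dots x_s$ and $y_0\dots y_s$. Then alternate between two ways of joining $x_0$ to $y_0$: by one link, and by two links through an extra vertex. A switch takes $3r$ updates, with deletions first. The graph stays bipartite with maximum degree at most $\Delta$.

For sets of $r$ colours, $\rho(X,Y)=|X\setminus Y|$ is a metric. Consecutive links have disjoint colour sets. Two links that are two positions apart both avoid the $r$ colours of the link between them. Their colour sets lie in a common set of size $r+b$, and so are at distance at most $b$.

Let $X_i$ and $Y_i$ be the colour sets of the links $x_{i-1}x_i$ and $y_{i-1}y_i$. In the first graph these links are $2i$ positions apart, so $\rho(X_i,Y_i)\le ib$. In the second graph they are $2i+1$ positions apart. Then $X_i$ is within distance $ib$ of a set disjoint from $Y_i$, so $\rho(X_i,Y_i)\ge r-ib$.

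By the triangle inequality, every switch recolours at least $r-2ib\ge r/2$ edges of these two links, for each $i\le s$. That is at least $sr/2$ recolourings for $3r$ updates. Over a long sequence of switches, the amortised recourse is $\Omega(s)=\Omega(\Delta/b)$. ∎
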